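\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\def\e{\varepsilon}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\Ad{\operatorname{Ad}}
\def\vol{\operatorname{vol}}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\Za{\mathcal Z}
\def\Oa{\mathcal O}

\begin{document}

\title{On Free Entropy of Automorphisms and Hyperbolic Volume.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define the free entropy of an automorphism of a tracial von Neumann algebra by counting matricial microstates for its orbits. Unlike free entropy dimension, it does not depend on a choice of generators, and it is an invariant of outer conjugacy. We prove analogues of Ruelle's inequality and of Pesin's formula for automorphisms of group von Neumann algebras. For every automorphism of a finitely generated free group or of a surface group, the entropy equals minus the $L^2$-torsion of the mapping torus. For the monodromy of a fibered hyperbolic $3$-manifold $Y$, it equals $\vol(Y)/6\pi$. We deduce that the II$_1$ factor of the group $\pi_1(Y\times_{S^1}Y)$ determines the volume of $Y$ and has trivial fundamental group.
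\end{abstract}

\maketitle

\section{Introduction.}

In \cite{V1,V2}, Voiculescu associated to a tuple $X$ of non-commutative random variables its free entropy dimension $\delta_0(X)$. By a formula of Jung \cite{J1},
\begin{equation}\label{jung}
\delta_0(X)=\limsup_{\e\to0}\frac{H_\e(X)}{|\log\e|},
\end{equation}
where $\exp(N^2H_\e(X))$ is, roughly, the number of $\e$-balls needed to cover the $N\times N$ microstates of $X$. If $X$ generates the group algebra of an infinite group $G$, then $\delta_0(X)=\delta_0(G)$ depends only on $G$. It is at most $\beta_1^{(2)}(G)+1$ \cite{CS}, with equality for free groups and surface groups \cite{V1,BDJ}. The hope was that $\delta_0$ depends only on the von Neumann algebra, so that counting microstates would recover an $L^2$-invariant of $G$ from $L(G)$.

Guionnet and Shlyakhtenko \cite{GS} examined the classical analogue of this problem. They found a fractal dimension, which is preserved by bi-Lipschitz changes of variables but not by continuous ones. Invariance under continuous changes of variables is now known to fail in the free case too. The free group factors are all isomorphic \cite{OAI}, and so are the $C^*$-algebras of semicircular systems with at least two elements \cite{Sh3}. This leaves the question of which $L^2$-invariants can be recovered from microstates without reference to generators.

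Smooth dynamics suggests an answer. Neither dimensions nor Lyapunov exponents survive a measurable change of variables. But the sum of the positive exponents, weighted by dimensions, does survive, because it is the entropy \cite{Pe,LY}. We show that the same happens in free probability, and that the invariant one obtains is $L^2$-torsion.

In the first part of the paper we define, for a trace-preserving automorphism $\alpha$ of $M=W^*(X)$,
\[
h(\alpha)=\sup_{\e>0}\lim_{m\to\infty}\frac1mH_\e\big(X,\alpha(X),\ldots,\alpha^{m-1}(X)\big).
\]
This number does not depend on $X$. It is unchanged if $\alpha$ is composed with an inner automorphism, and it is divided by $t^2$ under amplification by $t$.

The second part contains the main result. Let $\phi$ be an automorphism of an infinite finitely presented group $G$, and let $\alpha_\phi$ be the induced automorphism of $L(G)$. Let $\Lambda(\phi)$ be the sum of the positive Lyapunov exponents of $\phi$ on the space of $\ell^2$-cocycles of $G$, counted with von Neumann dimension. We prove that
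\[
h(\alpha_\phi)\le\Lambda(\phi),
\]
with equality if $G$ is sofic and $\delta_0(G)=\beta_1^{(2)}(G)+1$ (Theorems \ref{ruelle} and \ref{pesin}). Thus free entropy dimension plays the role that smoothness of the invariant measure plays in Pesin's formula. For free groups and surface groups we obtain
\[
h(\alpha_\phi)=-\rho^{(2)}(G\rtimes_\phi\Z),
\]
where $\rho^{(2)}$ is the $L^2$-torsion. In particular, if $\phi$ is the monodromy of an orientable finite-volume hyperbolic $3$-manifold $Y$ fibered over the circle, then
\[
h(\alpha_\phi)=\frac{\vol(Y)}{6\pi}.
\]
By \cite{OAI,Sh2}, all these monodromies act on one and the same factor $L(\F_2)$. This factor does not determine the genus of the fiber, but the outer conjugacy class of the automorphism determines the volume.

In the last part we obtain invariants of algebras. The volume of $Y$ is determined by the inclusion $L(G)\subset L(\pi_1Y)$. It is also determined by the abstract II$_1$ factor of the finitely presented group $\pi_1(Y\times_{S^1}Y)$:
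\[
L(\pi_1(Y'\times_{S^1}Y'))\cong L(\pi_1(Y\times_{S^1}Y))^t\quad\Longrightarrow\quad\vol(Y)=t\vol(Y').
\]
Hence this factor has trivial fundamental group and determines $Y$ up to finitely many possibilities (Theorem \ref{factor} and Corollary \ref{volume}). We do not prove that $L(\pi_1Y)$ alone determines the volume.

Our definition combines the Bowen--Dinaburg definition of topological entropy with the idea behind Jung's strong $1$-boundedness \cite{J2} and Hayes' $1$-bounded entropy \cite{H1}. Proposition \ref{props}(d) is modeled on the amplification formula of \cite{HJK}. Voiculescu \cite{V2} had considered the growth of free entropy dimension along the orbits of an automorphism. Along orbits of group generators that growth rate is zero. The Connes--St\o rmer entropy is different from ours: it vanishes for the free shift \cite{St}, for which $h$ is infinite. Passing from one scale to the next by linearizing relations is a method of Jung \cite{J3}. There and in \cite{Sh1}, Fuglede--Kadison determinants serve to bound the number of microstates from above. Here we show that the passage between scales costs almost nothing per unit of time, which turns it into a sharp lower bound. In commutative ergodic theory, determinants and $L^2$-torsion appear as entropies of algebraic actions \cite{LT,H2}.

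\section{The free entropy of an automorphism.}

The main result of this section is that $h(\alpha)$ can be computed from any generating set and depends only on the outer conjugacy class of $\alpha$. Throughout, $(M,\tau)$ is a tracial von Neumann algebra that embeds into an ultrapower of the hyperfinite II$_1$ factor. Automorphisms preserve $\tau$. On matrices, $\|\cdot\|_2$ refers to the normalized trace $\tr$.

Let $E$ be a finite set of contractions in $M$, and let $\Oa$ be a neighborhood of its $*$-law. Denote by $\Omega_N(E,\Oa)$ the set of families $(X_a)_{a\in E}$ of $N\times N$ contractions whose $*$-law is in $\Oa$. For $F\subset E$, let $K_\e(F,\Omega_N(E,\Oa))$ be the least number of sets of diameter at most $\e$, for the pseudometric $\max_{a\in F}\|X_a-X'_a\|_2$, that cover $\Omega_N(E,\Oa)$. Put
\[
H_\e(F)=\inf_{E\supset F,\ \Oa}\ \limsup_{N\to\infty}\frac1{N^2}\log K_\e(F,\Omega_N(E,\Oa)).
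\]
If $F$ generates $M$ we may take $E=F$, since sufficiently good microstates for $F$ extend to microstates for any given $E$. In that case \eqref{jung} holds.

\begin{lem}\label{basic}
Let $0<\e\le1$.

(a) We have $0\le H_\e(F)\le2|F|\log(5/\e)$ and $H_\e(F\cup F')\le H_\e(F)+H_\e(F')$. Moreover, $H_\e(\alpha(F))=H_\e(F)$ for every automorphism $\alpha$.

(b) Suppose that for each $b\in F'$ there is a $*$-polynomial $p_b$ with $\|b-p_b(F)\|_2<\eta$, and that $p_b$ is $L$-Lipschitz on tuples of contractions for the above pseudometric. Then $H_{L\e+2\eta}(F')\le H_\e(F)$.
\end{lem}

\begin{proof}
For (a), use the volume bound for coverings of a Euclidean ball and take common refinements of coverings. For (b), include $F'$ in $E$, and include the open conditions $\|X_b-p_b((X_a)_{a\in F})\|_2<\eta$ in $\Oa$.
\end{proof}

\begin{defn}
Let $F^m_\alpha=F\cup\alpha(F)\cup\cdots\cup\alpha^{m-1}(F)$. The \emph{free entropy of $\alpha$} is
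\[
h(\alpha)=\sup_{F,\e}h(\alpha,F,\e),\qquad h(\alpha,F,\e)=\lim_{m\to\infty}\frac1mH_\e(F_\alpha^m).
\]
The limit exists by subadditivity.
\end{defn}

If $M$ is a II$_1$ factor, then $\alpha$ induces an automorphism $\alpha^{(t)}$ of the amplification $M^t$, well defined up to an inner automorphism.

\begin{prop}\label{props}
(a) If $M$ is generated by a set $S$ of contractions, the supremum defining $h(\alpha)$ may be restricted to $F\subset S$.

(b) $h(\alpha^k)=|k|h(\alpha)$ for $k\ne0$.

(c) $h(\Ad u\circ\alpha)=h(\alpha)$ for every unitary $u\in M$.

(d) If $M$ is a II$_1$ factor, then $h(\alpha^{(t)})=t^{-2}h(\alpha)$.
\end{prop}

\begin{proof}
(a) Approximate the elements of a given $F'$ within $\eta$ by $L$-Lipschitz polynomials in some $F\subset S$. The same polynomials approximate $\alpha^j(F')$ in terms of $\alpha^j(F)$. By Lemma \ref{basic}(b), $h(\alpha,F',3\eta)\le h(\alpha,F,\eta/L)$.

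(b) For $k>0$ we have $h(\alpha^k,F,\e)\le kh(\alpha,F,\e)=h(\alpha^k,F_\alpha^k,\e)$. The case $k=-1$ follows from Lemma \ref{basic}(a).

(c) Let $\beta=\Ad u\circ\alpha$, so that $\beta^j=\Ad u_j\circ\alpha^j$ for some unitaries $u_j$. Fix $k$. For $j\in k\Z$, $0\le i<k$ and $a\in F$,
\[
\beta^{j+i}(a)=u_j\,\alpha^j(\beta^i(a))\,u_j^*.
\]
The right hand side is a $3$-Lipschitz polynomial in $u_j$ and $\alpha^j(F_\beta^k)$. Lemma \ref{basic} gives
\[
h(\beta,F,4\e)\le h(\alpha,F_\beta^k,\e)+\frac2k\log\frac5\e.
\]
Letting $k\to\infty$ we get $h(\beta)\le h(\alpha)$, and we conclude by symmetry.

(d) We may assume $t<1$. Let $p$ be a projection of trace $t$. Choose a finite-dimensional unital subalgebra $B\subset M$ containing $p$, in which $p$ has central support $1$. By (c) we may assume that $\alpha$ fixes $B$ pointwise, so that $\alpha^{(t)}=\alpha|_{pMp}$. Since $B$ and $pMp$ generate $M$, part (a) and subadditivity show that $h(\alpha)$ is the supremum of $h(\alpha,F,\e)$ over $F\subset pMp$ and $\e>0$.

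Write $H'_\e(F)$ for the quantity computed in $pMp$ with its normalized trace. Let $e\in M_N$ be a fixed projection of rank $\lfloor tN\rfloor$. A sufficiently good microstate for $pMp$ in $eM_Ne$ extends to a microstate for $M$, once we represent $B$ approximately in $M_N$ with $p\mapsto e$. Conversely, in a good microstate for $M$ we have $X_p\approx WeW^*$ for some unitary $W$. The matrices $eW^*X_aWe$, $a\in pMp$, then form a microstate for $pMp$, and together with $W$ they determine these $X_a$ up to an arbitrarily small error. Finally, $U(N)$ is covered by $(C/\e)^{N^2}$ sets of diameter $\e/2$ in operator norm. Hence
\[
t^2H'_{2\e/\sqrt t}(F)\le H_\e(F),\qquad H_{3\e}(F)\le t^2H'_\e(F)+\log(C/\e).
\]
Apply this to $F_\alpha^m$ and divide by $m$.
\end{proof}

\section{Lyapunov exponents and $L^2$-torsion.}

Let $G=\langle s_1,\ldots,s_n\mid r_1,\ldots,r_k\rangle$ be infinite and let $\phi\in\operatorname{Aut}(G)$. Let $\Gamma=G\rtimes_\phi\Z$, with stable letter $\theta$, so that $\theta g\theta^{-1}=\phi(g)$. We write $\Tr$ for the non-normalized trace on matrices over $L(\Gamma)$. Dimensions and spectral measures are taken with respect to $\Tr$.

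Fix words $w_i$ with $\phi(s_i)=w_i(s)$, and consider the matrices of Fox derivatives
\[
D=\Big(\frac{\partial r_i}{\partial s_j}\Big),\qquad J=\Big(\frac{\partial w_i}{\partial s_j}\Big).
\]
Let $J_m$ be the Fox matrix of the $m$-th iterate of the substitution $s_i\mapsto w_i$. These matrices act on $\ell^2(\Gamma)^n$ by left convolution.

Evaluation on the generators identifies the space of cocycles $c:G\to\ell^2(\Gamma)$ with $\Za=\ker D$. Let $P$ be the projection onto $\Za$. Since $G$ is infinite,
\[
d:=\Tr P=\beta_1^{(2)}(G)+1.
\]
If $c$ is a cocycle, so is $\theta^{-1}(c\circ\phi)$. Thus $A=\theta^{-1}J|_\Za$ is an operator on $\Za$, and $A^m=\theta^{-m}J_m|_\Za$. Let $\mu$ be the spectral measure of $|1-A|$ on $\Za$, and set
\[
\Lambda(\phi)=\int\log x\,d\mu(x),\qquad a_m=\Tr\log^+|J_mP|.
\]
So $\Lambda(\phi)$ is the logarithm of the Fuglede--Kadison determinant of $1-A$. The next lemma identifies it with the sum of the positive Lyapunov exponents.

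\begin{lem}\label{lyap}
We have $0\le\Lambda(\phi)<\infty$ and $\lim_{m\to\infty}a_m/m=\Lambda(\phi)$.
\end{lem}

\begin{proof}
The dual action of the circle on $L(\Gamma)$ fixes $L(G)$ and multiplies $\theta$ by scalars. It therefore fixes $P$ and sends $A$ to $zA$, for any $|z|=1$. Hence the Brown measure $\mu_A$ of $A$ is rotation invariant, and
\[
\Lambda(\phi)=\int\log|1-z|\,d\mu_A(z)=\int\log^+|z|\,d\mu_A(z).
\]
By the theorem of Haagerup and Schultz \cite[Theorem 8.1]{HS}, applied in a II$_1$ factor containing $A$, the operators $|A^m|^{1/m}$ converge strongly. The distribution of the limit is the image of $\mu_A$ under $z\mapsto|z|$. Since $a_m/m=\Tr\log^+(|A^m|^{1/m})$, the claim follows.
\end{proof}

\begin{lem}\label{torsion}
If $G$ is free, or is the fundamental group of a closed orientable surface of genus at least $2$, then $\Lambda(\phi)=-\rho^{(2)}(\Gamma)$ for the standard presentation.
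\end{lem}

\begin{proof}
Let $X$ be the presentation complex. The mapping torus of a cellular map inducing $\phi$ is a finite classifying space for $\Gamma$. Its $\ell^2$-cochain complex is the mapping cone of a chain map $1-A_*$ on $C^*(X;\ell^2\Gamma)$, with $A_0=\theta^{-1}$ and $A_1=\theta^{-1}J$. The formula for the torsion of a mapping cone \cite[Theorem 3.35]{Lu} gives
\[
\rho^{(2)}(\Gamma)=\sum_i(-1)^i\log\det(1-A_i).
\]
Recall that $\det(1\pm\gamma)=1$ if $\gamma\in\Gamma$ has infinite order. In the free case $A_1=A$, and we are done.

In the surface case, Nielsen's theorem lets us choose the $w_i$ so that the relator is sent to a conjugate of itself or of its inverse. Then $A_2=\pm\theta^{-1}g$ for some $g\in G$. Moreover, $D$ is onto, by Poincar\'e duality and non-amenability, and $DA_1=A_2D$. Hence $\det(1-A_1)=\det(1-A)\det(1-A_2)=\det(1-A)$.
\end{proof}

The linearized equations of an orbit of length $m$ are given by the operator
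\[
T_m(\xi_0,\ldots,\xi_m)=\Big((D\xi_j)_{0\le j\le m},\ (\xi_{j+1}-\theta^{-1}J\xi_j)_{0\le j<m}\Big),\qquad\xi_j\in\ell^2(\Gamma)^n.
\]
We need to count its small singular values, uniformly in $m$. Let $\nu$ be the restriction to $(0,\infty)$ of the spectral measure of $|D|$, and let $\sigma=\nu+2\mu$. If $G$ is sofic, the integer matrix $D$ is of determinant class \cite{ES}. Together with Lemma \ref{lyap}, this gives
\begin{equation}\label{logint}
\int_{[0,1]}|\log x|\,d\sigma(x)<\infty.
\end{equation}
From now on, $C$ denotes constants depending only on the presentation and on the words $w_i$.

\begin{lem}\label{count}
For all $m\ge1$ and $0<\lambda\le1/4$,
\[
\Tr1_{[0,\lambda]}(|T_m|)\le d+(m+1)\,\sigma\big([0,C\sqrt\lambda]\big).
\]
\end{lem}

It will be essential that the constant term is exactly $d$.

\begin{proof}
In the range of $1_{[0,\lambda]}(|T_m|)$, let $V$ consist of those $\xi$ with $1_{(0,\sqrt\lambda]}(|D|)\xi_j=0$ for all $j$. Its codimension in that range is at most $(m+1)\nu((0,\sqrt\lambda])$. For $\xi\in V$ put $\eta_j=P\xi_j$. Then $\|\xi-\eta\|\le\lambda^{-1/2}\|T_m\xi\|\le\sqrt\lambda\|\xi\|$. It follows that $\|\eta\|\ge\|\xi\|/2$ and $\|B_m\eta\|\le x\|\eta\|$, where $x=C\sqrt\lambda$ and
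\[
B_m:\Za^{m+1}\to\Za^m,\qquad(B_m\eta)_j=\eta_{j+1}-A\eta_j.
\]
The operator $B_m$ is onto, and its kernel has dimension $d$. Therefore
\[
\dim V\le\Tr1_{[0,x]}(|B_m|)=d+\Tr1_{[0,x^2]}(B_mB_m^*).
\]

Let $B$ be given by the same formula on $\ell^2(\Z;\Za)$, and let $e$ be the projection onto the coordinates $0,\ldots,m-1$. Then $B_mB_m^*=eBB^*e$. Under the Fourier transform, $B$ becomes multiplication by $z-A$, $|z|=1$. By the dual action, each $|z-A|$ has spectral measure $\mu$. The function $f(y)=(2-y/x^2)_+$ is convex and is at least $1$ on $[0,x^2]$. By Jensen's trace inequality,
\[
\Tr1_{[0,x^2]}(B_mB_m^*)\le\Tr\big(ef(BB^*)e\big)=m\int f(y^2)\,d\mu(y)\le2m\,\mu\big([0,\sqrt2x]\big).\qedhere
\]
\end{proof}

\section{Free entropy dimension and Pesin's formula.}

We keep the notation of the previous section. Let $S=\{s_1,\ldots,s_n\}\subset L(G)$ and $\alpha=\alpha_\phi$. For a $p$-tuple of matrices we write
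\[
|Z|=\Big(\frac1p\sum_{i=1}^p\|Z_i\|_2^2\Big)^{1/2}.
\]
Diameters refer to this norm unless we say otherwise.

Call $U\in U(N)^n$ \emph{good} if $\tr w(U)$ is close to $\tau(w(s))$ for all words $w$ in a given finite set. In each argument below, this finite set and the tolerance are chosen after all other parameters except $N$. Define
\[
\Phi:U(N)^n\to U(N)^n,\qquad\Phi(U)=(w_1(U),\ldots,w_n(U)).
\]
Since $\phi$ is an automorphism, $\Phi U,\ldots,\Phi^mU$ are as good as we wish when $U$ is good enough. Conversely, a sufficiently good microstate for $S_\alpha^{m+1}$ is arbitrarily close to such an orbit. So, up to multiplying $\e$ by a constant independent of $m$, we may compute $H_\e(S_\alpha^{m+1})$ by covering the good tuples in the metric $\max_{j\le m}|\Phi^jU-\Phi^jU'|$.

Let $B$ be a matrix over the real group ring of $\F_n$. We write $B(U)$ for the operator on tuples of anti-Hermitian matrices obtained by substituting $\Ad U_i$ for $s_i$. The anti-Hermitian matrices form a real space of dimension $N^2$, on which $\Ad w(U)$ has trace $N^2|\tr w(U)|^2$. Consequently:

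\smallskip
\noindent$(*)$ \emph{For good $U$, the joint $*$-moments of finitely many operators $B(U)$, divided by $N^2$, are as close as we wish to those of the corresponding matrices over $L(G)$.}
\smallskip

In particular, the number of singular values of $B(U)$ in a closed interval $I$ is at most $N^2(\Tr1_I(|B|)+\eta)$, for any prescribed $\eta>0$. We will also use the standard volume bound: an ellipsoid in $\mathbb R^q$ with semi-axes at most $\ell_1,\ldots,\ell_q$ can be covered by $C^q\prod_i\max(1,\ell_i/r)$ balls of radius $r$.

Words in unitaries have a useful Taylor expansion only for increments that are small in operator norm. The following lemma reduces us to that case at little cost.

\begin{lem}\label{split}
Let $0<\e<1/2$. A subset of $U(N)^p$ of diameter at most $\e$ can be split into at most
\[
(N+1)^p\exp\big(CpN^2\e|\log\e|\big)
\]
pieces, in each of which $\|U_i-U_i'\|\le3\sqrt\e$ for all $i$ and all $U,U'$.
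\end{lem}

\begin{proof}
Fix $U^0$ in the set. For $U$ in the set, let $R_i$ be the part of the singular value decomposition of $U_i-U_i^0$ with singular values above $\sqrt\e$. Then $\|U_i-U_i^0-R_i\|\le\sqrt\e$, $\|R_i\|\le2$, and $\sum_i\operatorname{rank}R_i\le pN\e$. There are at most $(N+1)^p$ possibilities for the ranks.

A matrix of rank $q$ and norm at most $2$ is a product of an $N\times q$ and a $q\times N$ matrix of norm at most $2$. So these matrices are covered by $(C/\sqrt\e)^{4qN}$ sets of diameter $\sqrt\e$ in operator norm. Split according to the sets containing $R_1,\ldots,R_p$.
\end{proof}

For unitary tuples $U,U'$, let $Z=Z(U,U')$ be the tuple of anti-Hermitian parts of the matrices $U_i'U_i^*$. Note that $|Z|\le|U'-U|$.

\begin{lem}\label{taylor}
Let $U,U'\in U(N)^n$ satisfy $\|U_i'-U_i\|\le\kappa$ and $\|U_i'-U_i\|_2\le\eta$ for all $i$. For every word $w$ of length $\ell$,
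\[
\Big\|w(U')w(U)^*-1-\sum_j\frac{\partial w}{\partial s_j}(U)Z_j\Big\|_2\le\ell^2\kappa\eta.
\]
\end{lem}

\begin{proof}
Let $Y_j=U_j'U_j^*-1$. By unitarity, $Y_j=Z_j-\frac12Y_j^*Y_j$ and $Y_j^*=-Z_j-\frac12Y_j^*Y_j$. We have $w(U')w(U)^*=\prod_{i=1}^\ell(1+V_i)$, where $V_i$ is a conjugate of some $Y_j$ or $Y_j^*$ by a prefix of $w(U)$. The product differs from $1+\sum V_i$ by at most $\binom\ell2\kappa\eta$ in $\|\cdot\|_2$. Replacing $Y_j$ and $Y_j^*$ by $Z_j$ and $-Z_j$ costs at most $\ell\kappa\eta/2$, and turns $\sum V_i$ into the sum of Fox derivatives.
\end{proof}

We first prove the analogue of Ruelle's inequality \cite{Ru}.

\begin{thm}\label{ruelle}
For every automorphism $\phi$ of an infinite finitely presented group, $h(\alpha_\phi)\le\Lambda(\phi)$.
\end{thm}

\begin{proof}
Fix $m$. We claim that for small $\e$ and large $N$, every set of good tuples of diameter at most $\e$ can be split into at most $\exp(N^2(a_m+C))$ pieces whose images under $\Phi^m$ have diameter at most $\e$.

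First apply Lemma \ref{split}, and fix $U$ in one of the pieces. Let $U'$ be in the same piece and $Z=Z(U,U')$. We may assume that the relations hold for $U$ and $U'$ up to $\e^2$. Lemma \ref{taylor} then gives $|D(U)Z|\le C\e^{3/2}$. It also gives
\[
\big|\big((\Phi^mU')_i(\Phi^mU)_i^*-1\big)_i-J_m(U)Z\big|\le\e/4,
\]
if $\e$ is small in terms of $m$. The vector $J_m(U)Z$ lies in the image of a ball of radius $C\e$ under
\[
L_\e(U)=J_m(U)\big(1+\e^{-1}D(U)^*D(U)\big)^{-1/2}.
\]
Let $L_\e=J_m(1+\e^{-1}D^*D)^{-1/2}$. By $(*)$ and the volume bound, this image is covered by $\exp(N^2(\Tr\log^+|L_\e|+C))$ balls of radius $\e/4$. As $\e\to0$, $L_\e$ tends to $J_mP$ boundedly and $*$-strongly, so $\Tr\log^+|L_\e|\to a_m$. This proves the claim.

Apply the claim successively at times $0,m,2m,\ldots$. By Proposition \ref{props}(a,b), $mh(\alpha)=h(\alpha^m)\le a_m+C$. Since $C$ does not depend on $m$, Lemma \ref{lyap} finishes the proof.
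\end{proof}

For the reverse inequality, we show that an orbit known to a fixed precision $\e_0$ can be located to an exponentially small precision at almost no cost, apart from that of the $d$ free parameters. Write
\[
\mathbf U=(U,\Phi U,\ldots,\Phi^mU)\in U(N)^{n(m+1)}
\]
for the orbit of $U$.

\begin{lem}\label{scales}
Assume that $G$ is sofic. There is a function $\omega$ with $\lim_{\e\to0}\omega(\e)=0$ and the following property. Let $\e_0$ be small, let $\e_{j+1}=\e_j^{9/8}$, and let $m,K\ge1$. Then for large $N$, every set of orbits of good tuples of diameter at most $\e_0$ can be split into at most
\[
\exp\Big(N^2\big(d|\log\e_K|+CK+(m+1)\omega(\e_0)\big)\Big)
\]
pieces of diameter at most $\e_K$.
\end{lem}

\begin{proof}
Consider a set of such orbits of diameter at most $\e=\e_j$. Apply Lemma \ref{split} with $p=n(m+1)$, and fix $\mathbf U$ in one of the pieces. For $\mathbf U'$ in that piece, let $\mathbf Z=(Z^0,\ldots,Z^m)=Z(\mathbf U,\mathbf U')$. Define
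\[
T(U)\mathbf Z=\Big((D(\Phi^iU)Z^i)_{0\le i\le m},\ (Z^{i+1}-J(\Phi^iU)Z^i)_{0\le i<m}\Big).
\]
Apply Lemma \ref{taylor} at each time $i$ to the relators and to the words $w_1,\ldots,w_n$, and sum the squares of the errors. Only words of bounded length occur. Hence
\[
|\mathbf Z|\le\e,\qquad|T(U)\mathbf Z|\le C\e^{3/2},
\]
with $C$ independent of $m$. So $\mathbf Z$ is within $C\e^{5/4}$ of the spectral subspace $W$ of $|T(U)|$ for the interval $[0,\e^{1/4}]$.

The matrix over $L(G)$ corresponding to $T(U)$ has blocks $\theta^iD\theta^{-i}$ and $\theta^iJ\theta^{-i}$. The substitution $Z^i=\theta^i\xi_i$ shows that it equals $T_m$ up to unitaries on both sides. By $(*)$ and Lemma \ref{count},
\[
\dim W\le N^2\Big(d+(m+1)\sigma\big([0,C\e^{1/8}]\big)+\e\Big).
\]
Cover the ball of radius $\e$ in $W$ by $(C\e^{-1/8})^{\dim W}$ balls of radius $\e^{9/8}/4$. By Lemma \ref{taylor} with $\ell=1$, the tuple $\mathbf Z$ determines $\mathbf U'$ up to $C\e^{3/2}$. So the resulting pieces have diameter at most $\e^{9/8}/2+C\e^{5/4}\le\e_{j+1}$, provided that $\e_0$ is small.

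For large $N$, the logarithm of the number of pieces created in this step, divided by $N^2$, is at most
\[
d\log\frac{\e_j}{\e_{j+1}}+C+C(m+1)\Big(\sigma\big([0,C\e_j^{1/8}]\big)+\e_j\Big)|\log\e_j|.
\]
We sum over $j<K$. The first terms telescope. Since $|\log\e_j|$ grows geometrically,
\[
\sum_{j\ge0}\sigma\big([0,C\e_j^{1/8}]\big)|\log\e_j|\le C'\int_{[0,C\e_0^{1/8}]}\log\frac Cx\,d\sigma(x).
\]
By \eqref{logint}, this tends to $0$ with $\e_0$. So does $\sum_j\e_j|\log\e_j|$.
\end{proof}

\begin{thm}\label{pesin}
Let $G$ be an infinite finitely presented sofic group with $\delta_0(G)=\beta_1^{(2)}(G)+1$. Then for every automorphism $\phi$ of $G$,
\[
h(\alpha_\phi)=\Lambda(\phi).
\]
\end{thm}

\begin{proof}
By Theorem \ref{ruelle} we need only the lower bound. We will estimate $H_r(S)$ from above, at a very small scale $r$, in terms of the number of orbits at a fixed scale $\e_0$. By \eqref{jung} and the hypothesis, there is a sequence of numbers $r\to0$ along which
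\begin{equation}\label{full}
H_{\sqrt n\,r}(S)\ge(d-o(1))|\log r|.
\end{equation}
Fix a small $\e_0$, and let $b\ge2$ bound the lengths of the words $w_i$. For small $r$ choose $m$ and $K$ so that
\[
m=\Big\lfloor\frac{|\log r|}{100\log b}\Big\rfloor,\qquad r^{0.95}\le\e_K\le r^{0.84}.
\]
This is possible because $0.95/0.84>9/8$. Note that $K=O(\log m)$. Put $\rho=\sqrt{m+1}\,\e_K$. Since $b^m\le r^{-0.01}$, we have, as $r\to0$,
\begin{equation}\label{hier}
\rho^{5/4}=o(r),\qquad b^m\rho^{1/4}=o(1),\qquad b^mr=o(\rho).
\end{equation}

Cover the orbits of good tuples by sets of diameter at most $\e_0$. We can do this with at most $\exp(N^2(H_{\e_0/C}(S_\alpha^{m+1})+1))$ sets, and
\begin{equation}\label{coarse}
H_{\e_0/C}(S_\alpha^{m+1})\le mh(\alpha)+o(m).
\end{equation}
Split each set by Lemma \ref{scales}. In each piece, $|U-U'|\le\rho$ and $|\Phi^mU-\Phi^mU'|\le\rho$. Split once more by Lemma \ref{split}, applied to the tuples $U$ at time $0$. This last splitting contributes $o(1)$ to the exponent.

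Fix $U$ in one of the pieces, and let $Z=Z(U,U')$ for $U'$ in that piece. The words defining $\Phi^m$ have length at most $b^m$. So $\|J_m(U)\|\le Cb^m$, and by Lemma \ref{taylor},
\[
|Z|\le\rho,\qquad|D(U)Z|\le C\rho^{3/2},\qquad|J_m(U)Z|\le\rho+Cb^{2m}\rho^{3/2}.
\]
Choose $\kappa\in[\rho^{1/4},2\rho^{1/4}]$ that is not an atom of $\nu$. Let $Q=1_{[0,\kappa]}(|D|)$ and $Q(U)=1_{[0,\kappa]}(|D(U)|)$, and put $Z'=Q(U)Z$. By \eqref{hier},
\[
|Z-Z'|\le C\rho^{5/4}=o(r),\qquad|Z'|\le\rho,\qquad|J_m(U)Z'|\le2\rho.
\]
Let $x_1,\ldots,x_q$ be the singular values of $J_m(U)$ restricted to the range of $Q(U)$. Then $Z'$ lies in an ellipsoid with semi-axes at most $\sqrt5\rho/\max(1,x_i)$. By \eqref{hier}, each of these bounds exceeds $r$. Hence the ellipsoid is covered by
\[
(C\rho/r)^q\prod_{i=1}^q\max(1,x_i)^{-1}
\]
balls of radius $r/4$. The corresponding sets of tuples $U'$ have diameter at most $r$.

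Since $\kappa$ is not an atom, $(*)$ applies to $Q(U)$ and $J_m(U)Q(U)$. Since $Q\ge P$, we have $\Tr\log^+|J_mQ|\ge a_m$. Moreover, $\Tr Q=d+\nu((0,\kappa])=d+o(1)$. Thus for good $U$,
\[
q\le N^2(d+o(1)),\qquad\sum_i\log^+x_i\ge N^2(a_m-1).
\]
As $\log(\rho/r)=O(m)$, the number of balls is at most $\exp(N^2(d\log(\rho/r)-a_m+o(m)))$.

Combining this with \eqref{coarse} and Lemma \ref{scales}, we find that
\begin{align*}
H_{\sqrt n\,r}(S)&\le mh(\alpha)+\big(d|\log\e_K|+m\omega(\e_0)\big)+\big(d\log(\rho/r)-a_m\big)+o(m)\\
&=d|\log r|+m\big(h(\alpha)+\omega(\e_0)-\Lambda(\phi)\big)+o(m).
\end{align*}
Since $|\log r|=O(m)$, comparison with \eqref{full} gives $h(\alpha)\ge\Lambda(\phi)-\omega(\e_0)$. Now let $\e_0\to0$.
\end{proof}

\begin{cor}\label{main}
Let $G$ be a free group of finite rank $n\ge2$, or the fundamental group of a closed orientable surface of genus $g\ge2$. Then for every $\phi\in\operatorname{Aut}(G)$,
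\[
h(\alpha_\phi)=-\rho^{(2)}(G\rtimes_\phi\Z).
\]
If $G\rtimes_\phi\Z=\pi_1Y$ for an orientable finite-volume hyperbolic $3$-manifold $Y$, then $h(\alpha_\phi)=\vol(Y)/6\pi$.
\end{cor}

\begin{proof}
These groups are residually finite, hence sofic. We have $\delta_0(\F_n)=n$ by \cite{V1,V2}, and $\delta_0(G)=2g-1$ for surface groups by \cite{BDJ}. In both cases this is $\beta_1^{(2)}(G)+1$. So Theorem \ref{pesin} and Lemma \ref{torsion} apply. Finally, $\rho^{(2)}(\pi_1Y)=-\vol(Y)/6\pi$; see \cite{LS} and \cite[Theorem 4.3]{Lu}.
\end{proof}

\begin{example}
(i) The automorphism $a\mapsto aba$, $b\mapsto ba$ of $\F_2$ is the monodromy of the figure-eight knot complement. Its free entropy is $2.0298\ldots/6\pi=0.1076\ldots$. By Proposition \ref{props}, its positive powers are pairwise not outer conjugate in $L(\F_2)$.

(ii) Let $\phi$ be induced by an orientation-preserving homeomorphism of a compact orientable surface of negative Euler characteristic. By \cite{LS}, $6\pi h(\alpha_\phi)$ is the total volume of the hyperbolic pieces of the mapping torus. So the entropy is positive exactly when some power of the mapping class has a pseudo-Anosov piece.

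(iii) The free shift on $L(\F_\infty)$ has infinite entropy. Indeed, independent Haar unitary matrices are asymptotically free, so $H_\e(F)\ge|F|\log(1/C\e)$ for a finite set $F$ of free generators. Now $L(\F_2)^t\cong L(\F_2)\cong L(\F_\infty)$ for all $t>0$ \cite{OAI}. Amplifying (i), we see that every value in $[0,\infty]$ is the entropy of an automorphism of $L(\F_2)$.
\end{example}

\section{Von Neumann algebraic invariance of volume.}

In this last section, $G$ is as in Corollary \ref{main}, and $\Gamma=G\rtimes_\phi\Z$ is either word-hyperbolic or a lattice in $PSL_2(\mathbb C)$. Primed letters refer to a second such group. In $\Gamma$, nontrivial elements have amenable centralizers, so they have infinitely many conjugates under $G$. Hence $L(G)'\cap L(\Gamma)=\mathbb C$, and all nonzero powers of $\alpha_\phi$ are outer.

Recall that if $\Z$ acts outerly on a factor $R$, then every unitary in $R\rtimes\Z$ that normalizes $R$ is a unitary of $R$ times a power of the implementing unitary. So the inclusion $R\subset R\rtimes\Z$ determines the generating automorphism up to inversion and inner perturbation. Proposition \ref{props} and Corollary \ref{main} therefore give:

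\begin{cor}
If the inclusion $L(G')\subset L(\Gamma')$ is isomorphic to the amplification by $t$ of $L(G)\subset L(\Gamma)$, then $\rho^{(2)}(\Gamma)=t^2\rho^{(2)}(\Gamma')$.
\end{cor}

To obtain an invariant of a single factor, consider the fiber product
\[
\Pi=\Gamma\times_\Z\Gamma=(G\times G)\rtimes_{\phi\times\phi}\Z\ \subset\ \Gamma\times\Gamma.
\]
In $L(\Pi)$ the two copies of $L(G)$ can be located by the prime factorization method of Ozawa and Popa \cite{OP}. We write $\prec$ for Popa's intertwining relation \cite{Po}. We use two consequences of the bi-exactness of $\Gamma$; see \cite{Oz,OP} and \cite[Chapter 15]{BO}:
\begin{enumerate}
\item[(S1)] In a corner of $L(\Gamma)$, the relative commutant of a non-amenable subfactor is atomic.
\item[(S2)] If $B\subset L(\Gamma\times\Gamma)$ has non-amenable relative commutant, then $B\prec L(\Gamma\times1)$ or $B\prec L(1\times\Gamma)$.
\end{enumerate}

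\begin{thm}\label{factor}
If $L(\Pi')\cong L(\Pi)^t$, then $\rho^{(2)}(\Gamma)=t\rho^{(2)}(\Gamma')$.
\end{thm}

\begin{proof}
Let $M=L(\Pi)$, $A_1=L(G\times1)$ and $A_2=L(1\times G)$. These two subfactors are each other's relative commutants, and $M=(A_1\bar\otimes A_2)\rtimes_{\alpha_\phi\otimes\alpha_\phi}\Z$. The isomorphism gives a second decomposition
\[
M=(B_1\bar\otimes B_2)\rtimes_{\beta_1\otimes\beta_2}\Z,\qquad\beta_1=\alpha_{\phi'}^{(1/t)},\quad\beta_2=\alpha_{\phi'},
\]
in which $B_1$ and $B_2$ are also each other's relative commutants. We will match corners of the two decompositions.

By (S2), after exchanging $A_1$ and $A_2$ if necessary, $B_1\prec L(\Gamma\times1)$ inside $L(\Gamma\times\Gamma)$. Then $B_1\prec A_1$ inside $M$. Indeed, otherwise Popa's criterion gives unitaries in $B_1$ whose Fourier coefficients tend to $0$ in $\ell^2$ on each coset of $G\times1$. But each coset of $\Gamma\times1$ meets $\Pi$ in one coset of $G\times1$, so this would contradict $B_1\prec L(\Gamma\times1)$.

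Thus there are projections $p_1\in B_1$ and $q_1\in A_1$, a unital normal homomorphism $\psi:p_1B_1p_1\to q_1A_1q_1$, and a nonzero partial isometry $v\in p_1Mq_1$ with $xv=v\psi(x)$ for $x\in p_1B_1p_1$. Let $Q$ be the image of $\psi$. By (S1), the algebra $\mathcal D=Q'\cap q_1L(\Gamma\times1)q_1$ is a direct sum of matrix algebras. The dual action of the circle fixes $Q$, and so preserves $\mathcal D$. It preserves each summand and acts on it by a one-parameter group of inner automorphisms. So $q_1$ is a sum of minimal projections of $\mathcal D$ that are fixed by the action, and hence lie in $A_1$. Cut $\psi$ by one of these projections $q$ with $vq\ne0$, and replace $v$ by the polar part of $vq$. We may thus assume that $\mathcal D=\mathbb Cq_1$. Then
\[
Q'\cap q_1Mq_1=M\cap\big(q_1\otimes L(\Gamma)\big)=q_1A_2.
\]
It follows that $v^*v=q_1q_2$ for a projection $q_2\in A_2$. Likewise $vv^*$ commutes with $p_1B_1p_1$, so $vv^*=p_1p_2$ for a projection $p_2\in B_2$.

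The map $x\mapsto v^*xv$ is an isomorphism of $p_1p_2Mp_1p_2$ onto $q_1q_2Mq_1q_2$. It carries $(p_1B_1p_1)p_2$ onto $Qq_2$. Taking relative commutants, we see that it carries $p_1(p_2B_2p_2)$ onto $q_1(q_2A_2q_2)$. Taking them again, we see that it carries $(p_1B_1p_1)p_2$ onto $(q_1A_1q_1)q_2$.

Let $x_i=\tau(q_i)$ and $y_i=\tau(p_i)$, so that $x_1x_2=y_1y_2$. The two corners of $M$ are crossed products by $\alpha_\phi^{(x_1)}\otimes\alpha_\phi^{(x_2)}$ and by $\beta_1^{(y_1)}\otimes\beta_2^{(y_2)}$. Our isomorphism identifies the base algebras, respecting their tensor decompositions. So it identifies these two automorphisms up to inversion and inner perturbation. A tensor product of automorphisms of II$_1$ factors is inner only if both are inner. Hence $\alpha_\phi^{(x_i)}$ is outer conjugate to $\beta_i^{(y_i)}$ or to its inverse, for $i=1,2$. By Proposition \ref{props},
\[
\frac{h(\alpha_\phi)}{x_1^2}=\frac{t^2h(\alpha_{\phi'})}{y_1^2},\qquad\frac{h(\alpha_\phi)}{x_2^2}=\frac{h(\alpha_{\phi'})}{y_2^2}.
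\]
Multiplying these equalities gives $h(\alpha_\phi)=th(\alpha_{\phi'})$. Corollary \ref{main} completes the proof.
\end{proof}

\begin{cor}\label{volume}
Let $Y$ be an orientable finite-volume hyperbolic $3$-manifold fibered over the circle. The II$_1$ factor $L(\pi_1(Y\times_{S^1}Y))$ determines $\vol(Y)$ and has trivial fundamental group. Up to isometry, only finitely many $Y$ give rise to a given factor.
\end{cor}

\begin{proof}
Here $\Pi=\pi_1(Y\times_{S^1}Y)$ and $\rho^{(2)}(\Gamma)=-\vol(Y)/6\pi\ne0$, so the first two statements follow from Theorem \ref{factor}. By the theorem of J\o rgensen and Thurston \cite{Th}, only finitely many hyperbolic $3$-manifolds have a given finite volume.
\end{proof}

In particular, the finite index subgroups $(G\times G)\rtimes k\Z$ of $\pi_1(Y\times_{S^1}Y)$, $k\ge1$, have pairwise non-isomorphic von Neumann algebras.

It is natural to ask whether the $1$-bounded entropy of $L(\pi_1Y)$ equals $h(\alpha_\phi)$. A positive answer would show that $L(\pi_1Y)$ itself determines the volume. Our argument does not give this: it counts segments of orbits of $\Phi$, whereas microstates for $\pi_1Y$ correspond to approximate fixed points of $\Phi$ modulo conjugation.

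\begin{thebibliography}{99}

\bibitem{BDJ} N. Brown, K. Dykema and K. Jung, \emph{Free entropy dimension in amalgamated free products}, Proc. London Math. Soc. 97 (2008).

\bibitem{BO} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{CS} A. Connes and D. Shlyakhtenko, \emph{$L^2$-homology for von Neumann algebras}, J. Reine Angew. Math. 586 (2005).

\bibitem{ES} G. Elek and E. Szab\'o, \emph{Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property}, Math. Ann. 332 (2005).

\bibitem{GS} A. Guionnet and D. Shlyakhtenko, \emph{On classical analogues of free entropy dimension}, J. Funct. Anal. 251 (2007).

\bibitem{HS} U. Haagerup and H. Schultz, \emph{Invariant subspaces for operators in a general II$_1$-factor}, Publ. Math. IH\'ES 109 (2009).

\bibitem{H2} B. Hayes, \emph{Fuglede--Kadison determinants and sofic entropy}, Geom. Funct. Anal. 26 (2016).

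\bibitem{H1} B. Hayes, \emph{$1$-bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. (2018).

\bibitem{HJK} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Property (T) and strong $1$-boundedness for von Neumann algebras}, arXiv:2107.03278.

\bibitem{J1} K. Jung, \emph{A free entropy dimension lemma}, Pacific J. Math. 211 (2003).

\bibitem{J2} K. Jung, \emph{Strongly $1$-bounded von Neumann algebras}, Geom. Funct. Anal. 17 (2007).

\bibitem{J3} K. Jung, \emph{The rank theorem and $L^2$-invariants in free entropy: global upper bounds}, arXiv:1602.04726.

\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms I, II}, Ann. of Math. 122 (1985).

\bibitem{LT} H. Li and A. Thom, \emph{Entropy, determinants, and $L^2$-torsion}, J. Amer. Math. Soc. 27 (2014).

\bibitem{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

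\bibitem{LS} W. L\"uck and T. Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999).

\bibitem{OAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint, September 2026.

\bibitem{Oz} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004).

\bibitem{OP} N. Ozawa and S. Popa, \emph{Some prime factorization results for type II$_1$ factors}, Invent. Math. 156 (2004).

\bibitem{Pe} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).

\bibitem{Po} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups I}, Invent. Math. 165 (2006).

\bibitem{Ru} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978).

\bibitem{Sh1} D. Shlyakhtenko, \emph{Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly $1$-bounded}, J. Operator Theory 85 (2021).

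\bibitem{Sh2} D. Shlyakhtenko, \emph{On the II$_1$ factors of Fuchsian groups}, arXiv:2609.11074.

\bibitem{Sh3} D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras}, arXiv:2610.19590.

\bibitem{St} E. St\o rmer, \emph{Entropy of some automorphisms of the II$_1$-factor of the free group in infinite number of generators}, Invent. Math. 110 (1992).

\bibitem{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem{V1} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory II}, Invent. Math. 118 (1994).

\bibitem{V2} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III}, Geom. Funct. Anal. 6 (1996).

\end{thebibliography}

\end{document}
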